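# Strategyproof location of many facilities in every metric space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give strategyproof mechanisms, without payments, that locate any number of facilities in any metric space. For $n$ agents and any $b\ge 1280\log_2 n$, the main mechanism always opens at most $k+b$ facilities. Its expected social cost is at most $2+9k/b$ times that of the best $k$ facilities. We also obtain a strategyproof 3-approximation for facility location with a uniform opening cost. A third mechanism opens at most $6k+3$ facilities in expectation and is a 3-approximation to the best $k$ facilities. In all three, every agent is free to use her nearest facility.

## 1. Introduction

There are $n\ge2$ agents with private locations $x_1,\dots,x_n$ in a metric space $(X,d)$. A mechanism maps their reports to a random finite set $W\subseteq X$ of facilities, and agent $i$ incurs cost $d(x_i,W)$. The mechanism is *strategyproof* if no agent can lower her expected cost by misreporting, whatever the others report. Write
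$$\operatorname{cost}(F)=\sum_j d(x_j,F),\qquad \mathrm{OPT}_k=\inf_{1\le|F|\le k}\operatorname{cost}(F).$$

### Previous results

Goel and Hann-Caruthers [1] asked how well strategyproof mechanisms can approximate social cost beyond the line. For one facility in the plane and odd $n$, they proved that the coordinate-wise median is the best deterministic anonymous mechanism, and they asked what randomization can achieve. The median is now known to have a constant ratio in every dimension [2] and to be optimal there among deterministic anonymous mechanisms [3]. Randomization gives $4/\pi$ in the plane [4].

For several facilities, a central question of Procaccia and Tennenholtz [5] and Lu et al. [6] is whether any constant ratio is possible. The best known results are as follows.

- **Two facilities.** The ratio is at most 4 in every metric space [6], at most $11/3$ in Ptolemaic spaces [7], and at most about 3.52 on the line [9].
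- **Three facilities on the line.** Aziz, Mackenzie and Suzuki [8] obtained ratio 8, and Jia [9] obtained ratio 6. Both mechanisms are manipulable for every $k\ge4$.
- **Any $k$ on the line.** The Equal Cost mechanism has ratio $n$ [10]. For $k\ge3$, deterministic anonymous mechanisms have unbounded ratio [11].
- **A uniform opening cost in place of a budget.** Fotakis and Tzamos [12] obtained ratio $O(\log n)$ on the line.

In general metrics, ratios $4k$ for $k$ facilities and 8 for uniform opening costs are known if the planner can *force* a selected agent to use the facility at her report [12]. To my knowledge, no constant-factor guarantee for general $k$ was known without such coercion, even on the line and even with extra facilities.

### New results

All three theorems hold in every metric space. The mechanisms are anonymous and open facilities only at reported locations.

**Theorem 1.** For every $k\ge1$ and every integer $b\ge1280\log_2 n$, there is a strategyproof mechanism that always opens at most $k+b$ facilities and satisfies
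$$\mathbb E\operatorname{cost}(W)\le\Big(2+\frac{9k}{b}\Big)\mathrm{OPT}_k .$$

Thus $(1+\varepsilon)k+O(\log n)$ facilities give ratio $2+9/\varepsilon$. The term 2 is necessary for any mechanism that opens $o(n)$ facilities, all at reports: put the agents at the leaves of a star.

**Theorem 2.** For every opening cost $f>0$, there is a strategyproof mechanism, running in time $O(n^2)$, such that for every finite nonempty $F\subseteq X$,
$$\mathbb E\big[f|W|+\operatorname{cost}(W)\big]\le 3\big(f|F|+\operatorname{cost}(F)\big).$$

**Theorem 3.** For every integer $m\ge2$, there is a strategyproof mechanism with $\mathbb E|W|\le3(m+1)$ and
$$\mathbb E\operatorname{cost}(W)\le\Big(2+\frac{k}{m-k}\Big)\mathrm{OPT}_k\qquad\text{for all }k<m .$$

Theorem 2 involves no relaxation of the model. Theorems 1 and 3 use extra facilities, so they do not settle the question with exactly $k$ facilities. I make no efficiency claim for those two mechanisms, and the constants are not optimized.

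### Ideas and credit

Each agent draws a ball of random radius around her report, and we open the centres of the balls that contain no other ball. An agent who is not selected then changes nothing, and an agent who is selected can only close other facilities. This makes the rule strategyproof at a fixed scale (Section 2). The main work is to choose the scale from the reports (Section 3) and to enforce a hard budget (Section 4) while preserving exact strategyproofness.

The selection rule is the nucleation rule of the Johnson–Mehl growth model [13], and is related to clustering by exponential shifts [14]. Opening with probability roughly proportional to distance comes from [15, 6]. Random anchors appear in [6, 8]. Using strict incentives to absorb a small error is in the spirit of [16].

## 2. The rule at a fixed scale

A *configuration* is a finite nonempty family of points $(y,h)$, with locations $y\in X$ and distinct *heights* $h\ge0$. The point $(y,h)$ *dominates* another point $(y',h')$ if
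$$h+d(y,y')\le h'.$$
By the triangle inequality this is a strict partial order. The undominated points are the *winners*, and $W$ is the set of their locations. The *envelope* of the configuration is
$$C(v)=\min_{(y,h)}\big(h+d(v,y)\big).$$

**Lemma 1.**

(a) $C$ is 1-Lipschitz, and $d(v,W)\le C(v)$.

(b) Insert a point $(z,h)$. If $h>C(z)$, the winners do not change. If $h<C(z)$, the new point wins and every other winner was already a winner. Lowering $h$ further can only remove other winners.

(c) Multiplying all heights by a factor at least 1 can only remove winners.

*Proof.* For (a), $C$ is a minimum of 1-Lipschitz functions. Replacing a point by one that dominates it does not increase $h+d(v,y)$, so the minimum is attained at a winner. For (b), the new point is dominated exactly when $h\ge C(z)$. In that case, by transitivity, everything it dominates was already dominated. The remaining claims follow directly from the definition. ∎

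Throughout, $\xi_1,\dots,\xi_n$ are independent exponential variables of mean 1.

**Mechanism $M_\lambda$** (for $\lambda>0$). Give agent $j$'s report the height $H_j=\lambda\xi_j$, and open the winners.

**Lemma 2.** $M_\lambda$ is strategyproof, even conditionally on the other agents' heights.

*Proof.* Let an agent at $x$ report $z$, and put $\delta=d(x,z)$. In the configuration of the other agents, let $C=C(x)$ and $D=d(x,W)\le C$. Put $\varphi(u)=1-e^{-u/\lambda}$.

By Lemma 1, her truthful cost is $D-\varphi(C)D$. Her cost after reporting $z$ is at least $D-\varphi(C+\delta)(D-\delta)_+$. If $\delta\ge D$ we are done. Otherwise concavity of $\varphi$ gives
$$\varphi(C+\delta)(D-\delta)\le\varphi(C)\Big(1+\frac\delta D\Big)(D-\delta)\le\varphi(C)D.\qquad∎$$

**Lemma 3.** Let $F\subseteq X$ be finite and nonempty. Under $M_\lambda$:

(a) $\mathbb E\operatorname{cost}(W)\le\lambda|F|+2(1-1/n)\operatorname{cost}(F)$.

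(b) $|W|$ is stochastically at most $|F|+\mathrm{Poisson}(2\operatorname{cost}(F)/\lambda)$.

Part (b) also holds for heights $\ell_j+\lambda\xi_j$ with arbitrary constants $\ell_j\ge0$. If, in addition, $r$ of the heights are fixed arbitrarily, it holds with an extra term $r$.

*Proof.* Group the agents into clusters by their nearest point of $F$, and put $c_j=d(x_j,F)$. Within a cluster, $d(x_i,x_j)\le c_i+c_j$.

(a) In a cluster $A$, let $i$ have the smallest height. Then $i$ is uniform in $A$ and $\mathbb EH_i=\lambda/|A|$. By Lemma 1(a), $d(x_j,W)\le H_i+d(x_i,x_j)$. So the expected cost of $A$ is at most
$$\lambda+\frac1{|A|}\sum_{i\ne j\in A}(c_i+c_j)=\lambda+2\Big(1-\frac1{|A|}\Big)\sum_{j\in A}c_j .$$

(b) In a cluster, let $i$ minimize $H_i+c_i$, and call the minimum $s$. Another member $j$ can win only if $H_j<s+c_j$. Given $i$ and $s$, the other heights are independent, each conditioned on $H_j>s-c_j$. By memorylessness, $H_j<s+c_j$ has conditional probability at most $1-e^{-2c_j/\lambda}$, with or without the shifts $\ell_j$. Such an indicator is stochastically at most $\mathrm{Poisson}(2c_j/\lambda)$. Now sum over agents and clusters.

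For the last claim, delete the $r$ agents. This does not remove any other winner. ∎

**Proof of Theorem 2.** Use $M_{2f}$, which is strategyproof by Lemma 2. By Lemma 3, its expected objective is at most
$$\big(f|F|+\operatorname{cost}(F)\big)+\big(2f|F|+2\operatorname{cost}(F)\big).\qquad∎$$

## 3. Choosing the scale from the reports

Lemma 3 suggests taking $\lambda$ proportional to $\mathrm{OPT}_k/b$. But an agent might then misreport to lower $\lambda$ and have more facilities opened. To prevent this, we measure the optimum in an $\ell_p$ norm with $p$ slightly above 1. Set
$$\eta=\frac1{\log_2n},\qquad p=1+\eta\le2,\qquad a=\frac b8\ge\frac{160}\eta,$$
$$\Lambda(x_1,\dots,x_n)=\frac1a\inf_{1\le|F|\le k}\Big(\sum_jd(x_j,F)^p\Big)^{1/p}.$$
Since $n^{1-1/p}\le n^\eta=2$,
$$\frac{\mathrm{OPT}_k}{2a}\le\Lambda\le\frac{\mathrm{OPT}_k}a.\tag{1}$$
Moving one report by $\delta$ changes $\Lambda$ by at most $\delta/a\le\delta$. Also, $\Lambda=0$ exactly when there are at most $k$ distinct reports.

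In this section and the next, agent $i$ is located at $x$ and considers reporting $z$, with $\delta=d(x,z)>0$. Let $\lambda$ and $\lambda'$ be the values of $\Lambda$ under the truthful and false reports. For now, assume both are positive.

*Anchoring* an agent $I$ means setting her height to 0. Let $T_I(s)$ and $V_I(s)$ be agent $i$'s expected costs under $M_s$ with $I$ anchored, when $i$ reports $x$ and $z$ respectively. Both are nondecreasing in $s$ by Lemma 1(c). Both are right-continuous, because domination is defined by weak inequalities.

**Proposition 4.** For every $I\ne i$, we have $T_I(\lambda)\le V_I(\lambda')$.

The proof moves the agent's weight continuously from $z$ to $x$. We first establish the differential inequality that this requires.

### 3.1 A Poisson inequality

Take an anchor of height 0 and a finite list of *sites* in $X$ that includes $x$ and $z$. At each site $y$, place points whose heights form an independent Poisson process of rate $\nu_y\ge0$. Only the lowest point at a site can win, and its height is exponential with rate $\nu_y$.

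Points higher than the diameter of the sites and the anchor are dominated by the anchor, so we discard them. This leaves a finite configuration $\omega$. Write
$$D=D(\omega)=d(x,W),\qquad C=C(x),\qquad d_y=d(x,y),$$
$$G(y)=\mathbb E\int_0^{C(y)}\big[D(\omega)-D(\omega+(y,h))\big]\,dh .$$

We use two standard facts about finite Poisson processes [17, Chapters 4 and 19]. The perturbation formula, together with Lemma 1(b), gives
$$\partial\,\mathbb ED/\partial\nu_y=-G(y).\tag{2}$$
The Mecke equation says that for nonnegative $\psi$, summing over the Poisson points,
$$\mathbb E\sum_{(y,h)\in\omega}\psi(y,h,\omega)=\sum_y\nu_y\int\mathbb E\,\psi\big(y,h,\omega+(y,h)\big)\,dh .$$

**Lemma 5.** Let $R>0$, $\rho=\min(\delta,R)$ and $q_y=(1-d_y/R)_+^p$. Suppose that
$$0\le\kappa\le\frac{2\rho}a\qquad\text{and}\qquad\kappa\sum_y\nu_yq_y\le\frac1p .$$
Then $\kappa\sum_y\nu_yG(y)\le G(x)-G(z)$.

*Proof.* **Step 1: the loss from misreporting.** By Lemma 1,
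$$G(x)=\mathbb E[CD],\qquad G(y)\le\mathbb Eg_y,\quad\text{where }g_y=C(y)(D-d_y)_+ .$$
Define
$$\sigma=CD-(C+\delta)(D-\delta)_+,\qquad U=\int_0^{C(z)}\big[D(\omega+(z,h))-\min(\delta,D)\big]\,dh .$$
The integrand in $U$ is nonnegative. Since $C(z)\le C+\delta$,
$$G(x)-G(z)\ge\mathbb E\sigma+\mathbb EU.\tag{3}$$
If $D\le\delta$, then $\sigma=CD$. If $D>\delta$, then $\sigma=\delta(C-D+\delta)\ge\delta^2$. In both cases $\sigma\ge\min(\delta,D)(C-D)\ge0$.

**Step 2: two lower bounds.** If $d_y<D$ and $h<C(y)$, then $(y,h)$ is the unique winner nearest to $x$ in $\omega'=\omega+(y,h)$. A configuration has at most one such winner. So the Mecke equation gives, for every nonnegative functional $\Psi$,
$$\mathbb E\Psi\ge\sum_y\nu_y\,\mathbb E\Big[\mathbf 1_{d_y<D}\int_0^{C(y)}\Psi(\omega+(y,h))\,dh\Big].$$

First take $\Psi=\sigma$. We have $\sigma(\omega')\ge\min(\delta,d_y)\min(C-d_y,h)$ and $C(y)\ge C-d_y$. Integrating over $h$ gives
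$$\mathbb E\sigma\ge\sum_y\nu_y\mathbb E\alpha_y,\qquad\alpha_y=\tfrac12\,\mathbf 1_{d_y<D}\,\min(\delta,d_y)\,C(y)\,(C-d_y).\tag{4}$$

Next take $\Psi=U$, and suppose $d_y<\delta<D$. Insert $(z,h')$ into $\omega'$ with $h'<h-\delta-d_y$. This point dominates $(y,h)$. It also wins, because $h'<C(y)-d(y,z)\le C(z)$. The distance from $x$ to the winners therefore rises from $d_y$ to $\delta$. Hence $U(\omega')\ge(\delta-d_y)(h-\delta-d_y)_+$, and
$$\mathbb EU\ge\sum_y\nu_y\mathbb E\gamma_y,\qquad\gamma_y=\tfrac12\,\mathbf 1_{d_y<\delta<D}\,(\delta-d_y)\,(C-\delta-2d_y)_+^2.\tag{5}$$

**Step 3: a pointwise bound.** We claim that for $0<\beta\le1$,
$$g_y\le(1+\beta)\,q_y\sigma+\frac{20\,\alpha_y}\rho+\frac{9\,\gamma_y}{\beta\rho}.\tag{6}$$
We may assume $d_y<D$. Note that $\alpha_y\ge\frac12\min(\delta,d_y)\,g_y$. If $d_y\ge\rho/4$, this gives $g_y\le8\alpha_y/\rho$, and (6) holds.

Now let $d_y<\rho/4$. Bernoulli's inequality gives $1-q_y\le2d_y/\rho$, so
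$$(1-q_y)g_y\le4\alpha_y/\rho .$$
Also $g_y\le(C+d_y)(D-d_y)\le CD$. If $D\le\delta$, then $CD=\sigma$ and (6) follows.

If $D>\delta$, put $v=(C-\delta-2d_y)_+$. Then $D-\delta\le v+2d_y$ and $C+\delta\le\min(v+3\delta,\,2C)$. Therefore
$$CD-\sigma=(C+\delta)(D-\delta)\le v(v+3\delta)+4Cd_y\le\beta\delta^2+\frac{13}{4\beta}v^2+4Cd_y .$$
We bound these three terms in turn.

- Step 1 gives $\delta^2\le\sigma$.
- Since $\gamma_y\ge\frac38\delta v^2$, the second term is at most $9\gamma_y/(\beta\rho)$.
- Since $d_y<C/4$, we have $\alpha_y\ge\frac9{32}d_yC^2$. As $C>\rho$, the third term is at most $15\alpha_y/\rho$.

Multiplying the resulting bound on $g_y$ by $q_y\le1$ and adding the bound on $(1-q_y)g_y$ proves (6).

**Step 4: summation.** Take $\beta=\eta/2$. Multiply (6) by $\kappa\nu_y$, sum over $y$, and take expectations. By (4), (5) and the hypotheses,
$$\kappa\sum_y\nu_yG(y)\le\Big(\frac{1+\eta/2}{1+\eta}+\frac{40}a\Big)\mathbb E\sigma+\frac{36}{\eta a}\,\mathbb EU .$$
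Both coefficients are at most 1, because $\frac{1+\eta/2}{1+\eta}\le1-\frac\eta4$ and $a\ge160/\eta$. Now apply (3). ∎

### 3.2 Proof of Proposition 4

A truthful agent's cost is at most her own height, so $T_I(\lambda)\le\lambda$. If every report in the false profile is at distance at least $\lambda$ from $x$, we are done. Assume that some report is closer.

Fix any nonempty $F$ with $|F|\le k$. Put $c(\cdot)=d(\cdot,F)$ and $R=c(x)$. For $0\le\mu\le1$ define
$$Z_\mu=\sum_{j\ne i}c(x_j)^p+\mu R^p+(1-\mu)c(z)^p,\qquad\lambda_\mu=Z_\mu^{1/p}/a .$$
Then $\lambda_1\ge\lambda$, and $F$ can be chosen with $\lambda_0\ge\lambda'$ arbitrarily close to $\lambda'$. By monotonicity and right-continuity, it suffices to prove $T_I(\lambda_1)\le V_I(\lambda_0)$.

If $R\le c(z)$, then $\lambda_1\le\lambda_0$, and the claim follows from Lemma 2 and monotonicity. So let $R>c(z)$, which gives $Z_\mu\ge Z_0$. Some report in the false profile lies within $\lambda$ of $x$, so
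$$R\le Z_0^{1/p}+\lambda\le Z_0^{1/p}+\big(Z_0^{1/p}+R\big)/a .$$
Hence $R\le2Z_0^{1/p}\le2Z_\mu^{1/p}$.

Use the Poisson model anchored at $x_I$. Give weight $w_y=1$ to each site $x_j$ with $j\ne i,I$, weight $\mu$ to the site $x$, and weight $1-\mu$ to the site $z$. Set $\nu_y=w_y/\lambda_\mu$ and $\Phi(\mu)=\mathbb ED$. Then $\Phi(0)=V_I(\lambda_0)$ and $\Phi(1)=T_I(\lambda_1)$. By (2),
$$\lambda_\mu\Phi'(\mu)=\kappa\sum_y\nu_yG(y)-\big(G(x)-G(z)\big),\qquad\kappa=\frac{d\lambda_\mu}{d\mu}=\frac{\lambda_\mu\big(R^p-c(z)^p\big)}{pZ_\mu}.$$

It remains to check the hypotheses of Lemma 5. Since $R-c(z)\le\rho=\min(\delta,R)$,
$$0\le\kappa\le\frac\rho a\Big(\frac R{Z_\mu^{1/p}}\Big)^{p-1}\le\frac{2\rho}a .$$
Since $R^pq_y=(R-d_y)_+^p\le c(y)^p$,
$$\kappa\sum_y\nu_yq_y\le\frac{\sum_yw_y\,c(y)^p}{pZ_\mu}\le\frac1p .$$
Thus $\Phi'\le0$, as required. ∎

### 3.3 The incentive is strict

Let $T$ be agent $i$'s expected cost under $M_\lambda$ when she reports $x$. Let $V$ be her expected cost under $M_{\lambda'}$ when she reports $z$. No agent is anchored here.

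**Lemma 6.**
$$V-T\ge\frac1n\max\Big\{\delta e^{-2n\delta/\lambda'},\ \frac V{1+\lambda'/\delta}\Big\}.$$

*Proof.* Subtracting the smallest height from all heights does not change the winners. By memorylessness, $M_s$ is therefore the uniform mixture of its $n$ anchored versions. Since $T_i(\lambda)=0$, Proposition 4 gives $V-T\ge V_i/n$, where $V_i=V_i(\lambda')$.

If all other heights exceed $2\delta$, the anchor at $z$ dominates every other report within $\delta$ of $x$. Hence $V_i\ge\delta e^{-2n\delta/\lambda'}$.

For the second bound, fix the other heights. Let $C$ be their envelope and $D$ the distance from $x$ to their winners. Let $D_h$ be the distance from $x$ to the winners after inserting $(z,h)$. By Lemma 1, $D_0\ge\min(\delta,D)$ and
$$D_h\le D_0+(D-\delta)_+\mathbf 1_{h\ge C(z)} .$$
The last term vanishes unless $D>\delta$, and in that case $D_0=\delta$. Since $C(z)\ge D-\delta$, its mean over $h$ is at most $\sup_{u\ge0}ue^{-u/\lambda'}\le\lambda'$. Thus $V\le(1+\lambda'/\delta)V_i$. ∎

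## 4. The hard budget: proof of Theorem 1

**The mechanism.** If $\Lambda=0$, open all distinct reports. Otherwise, run $M_\Lambda$ with fresh randomness until it selects at most $k+b$ facilities, and open those.

Call a run *bad* if it selects more than $k+b$ facilities. By (1) and Lemma 3(b), its probability is at most
$$\Pr\big[\mathrm{Poisson}(b/2)\ge b-2\big]\le e^{b/2}\,2^{2-b}\le2^{-b/4}=:\tau,\qquad\tau\le n^{-320}.\tag{7}$$
This bound remains valid if up to three heights are fixed and the others are conditioned on individual lower bounds.

**Cost.** By Lemma 3(a) and (1), the expected cost is at most
$$\frac{2-2/n+8k/b}{1-\tau}\,\mathrm{OPT}_k\le\Big(2+\frac{9k}b\Big)\mathrm{OPT}_k .$$

**Degenerate scales.** If $\lambda=0$, the truthful cost is zero. If $\lambda>0=\lambda'$, the false profile has a set $F$ of at most $k$ distinct reports. The agent's cost after misreporting is then $d(x,F)\ge a\lambda$, while her truthful cost is at most $\lambda/(1-\tau)$. So assume $\lambda,\lambda'>0$.

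Couple a truthful run and a false run by using the same $\xi_j$. Let $D,D'$ be the agent's costs in these runs and $B,B'$ the events that they are bad. Put
$$\pi=\Pr B,\qquad\pi'=\Pr B',\qquad Q=\mathbb E[D\mathbf 1_B],\qquad Q'=\mathbb E[D'\mathbf 1_{B'}].$$
Strategyproofness is the inequality
$$\frac{T-Q}{1-\pi}\le\frac{V-Q'}{1-\pi'}.\tag{8}$$

### Small deviations: $\delta\le\lambda/(4n)$

Put $\varepsilon=\delta/\lambda\le1/8$. Since $|\lambda-\lambda'|\le\delta$, Lemma 6 gives $V-T\ge\delta/(3n)$.

Agent $j$ dominates agent $l$ when $\xi_l-\xi_j$ is at least the distance between their reports divided by the scale. Let $s$ be the smaller of the two thresholds in the coupled runs. The larger is at most $s+2\varepsilon(1+s)$. Let $Y_{jl}$ be the event that $\xi_l-\xi_j$ lies between them.

On $\{\xi_l>\xi_j\}$, the pair $(u,g)=(\xi_j,\xi_l-\xi_j)$ has density $e^{-2u-g}$. Either $\xi_i\le u+g$, or $\xi_i$ is independent of the pair. In both cases, integrating over $u$ gives
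$$\mathbb E\big[(1+\xi_i)\mathbf 1_{Y_{jl}}\big]\le\int_s^{s+2\varepsilon(1+s)}(1+g)e^{-g}\,dg\le2\varepsilon(1+s)^2e^{-s}\le3\varepsilon .$$
Let $Y=\bigcup_{j\ne l}Y_{jl}$. Conditioning on $\xi_i,\xi_j,\xi_l$ and applying (7), we get
$$\mathbb E\big[(1+\xi_i)\mathbf 1_Y\mathbf 1_{B\cup B'}\big]\le6n^2\tau\varepsilon .$$

Outside $Y$, the same agents win in both runs. There $B$ and $B'$ coincide, and $|D-D'|\le\delta$. Everywhere, Lemma 1(a) gives $D,D'\le2\lambda(1+\xi_i)$. Consequently
$$|\pi-\pi'|\le6n^2\tau\varepsilon,\qquad|Q-Q'|\le\tau\delta+12n^2\tau\delta\le13n^2\tau\delta .$$
Using $0\le T-Q\le\lambda$, we obtain
$$\begin{aligned}(V-Q')(1-\pi)-(T-Q)(1-\pi')&=(V-T+Q-Q')(1-\pi)-(T-Q)(\pi-\pi')\\&\ge\tfrac12\Big(\frac\delta{3n}-13n^2\tau\delta\Big)-6n^2\tau\delta>0 .\end{aligned}$$
This proves (8).

### Large deviations: $\delta>\lambda/(4n)$

Now $\lambda'/\delta\le4n+1$, so Lemma 6 gives $T\le\big(1-\frac1{5n^2}\big)V$. We show below that
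$$Q'\le10n\tau V.\tag{9}$$
Then (8) follows, because
$$\frac{T-Q}{1-\pi}\le\frac{1-1/(5n^2)}{1-\tau}\,V\le(1-10n\tau)V\le\frac{V-Q'}{1-\pi'} .$$

To prove (9), work in the false run. Let $d_j$ be the distance from $x$ to agent $j$'s report. Let $J$ be the almost surely unique minimizer of $H_j+d_j$, and let $C$ be the minimum. Agent $J$ wins, so $D'\le d_J$. Given $(J,C)$, the other heights are independent, each conditioned on $H_l>C-d_l$. Thus (7) gives
$$Q'\le\tau\,\mathbb Ed_J .$$

Let $r$ be the smallest value $d_j$ for which $\sum_{l:\,d_l\le d_j}d_l>\lambda'/4$, with $r=\infty$ if there is none. An agent $l\ne J$ can win only if $H_l<C+d_l$. Given $(J,C)$, this has probability at most $2d_l/\lambda'$. So with conditional probability at least $1/2$, no agent $l\ne J$ with $d_l<r$ wins. Hence
$$\mathbb E\min(d_J,r)\le2V .$$

If $r=\infty$, this proves (9). Otherwise $r=d_j$ for some $j$, and $r\ge\lambda'/(4n)$. Conditioning on all heights other than $H_j$ shows that $\mathbb E(C-r)_+=\lambda'\Pr[J=j]$. Therefore
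$$\mathbb E(d_J-r)_+\le\lambda'\Pr[J=j]\le4nr\Pr[J=j]\le4n\,\mathbb E\min(d_J,r).$$
So $\mathbb Ed_J\le(8n+2)V\le10nV$. This proves (9) and completes the proof of Theorem 1. ∎

## 5. Removing the dependence on $n$: proof of Theorem 3

**The mechanism.** If there are at most $m$ distinct reports, open them all. Otherwise draw $\xi_1,\dots,\xi_n$ and set
$$\lambda^*=\max_{|A|=m+1}\ \min_{j\ne l\in A}\frac{d(x_j,x_l)}{\xi_j+\xi_l},$$
where $A$ ranges over sets of agents. Open the winners for the heights $\lambda^*\xi_j$.

Let $\lambda_{-j}\le\lambda^*$ be the same quantity computed without agent $j$, with an empty maximum equal to 0.

**Claim.** If $\lambda^*>0$ and agent $j$ is dominated at scale $\lambda^*$, then $\lambda_{-j}=\lambda^*$.

*Proof.* Let $i$ dominate $j$, and let $A$ attain the maximum. We may assume $j\in A$. Then $i\notin A$, because $d(x_i,x_j)\le\lambda^*(\xi_j-\xi_i)$. For $l\in A\setminus\{j\}$,
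$$d(x_i,x_l)\ge\lambda^*(\xi_j+\xi_l)-\lambda^*(\xi_j-\xi_i)=\lambda^*(\xi_i+\xi_l).$$
So we can replace $j$ by $i$ in $A$. ∎

**Incentives.** Fix the other agents' reports and variables. Suppose first that $\lambda_{-j}=0$. Then either all reports are opened or, by the Claim, $j$ wins. Her truthful cost is zero.

Otherwise, let $C$ be the envelope of the others at scale $\lambda_{-j}$, and let $j$ report any $z$.

- If $\lambda_{-j}\xi_j>C(z)$, she is dominated at scale $\lambda_{-j}$, hence also at scale $\lambda^*$. By the Claim, the outcome is the same as without her.
- If $\lambda_{-j}\xi_j<C(z)$, she wins, since otherwise the Claim gives a contradiction. By Lemma 1(b,c), every other winner also wins without her.

These are the only facts used in the proof of Lemma 2. That proof therefore applies with $\lambda=\lambda_{-j}$.

**Number of facilities.** Assume there are more than $m$ distinct reports. Call $j$ *isolated* if
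$$d(x_i,x_j)>\lambda_{-j}(\xi_i+\xi_j)\quad\text{whenever }\xi_i<\xi_j .$$
At most $m+1$ agents are isolated. Otherwise, take $m+2$ of them and remove the one, $j$, with the smallest $\lambda_{-j}$. The remaining $m+1$ contradict the definition of $\lambda_{-j}$.

If $\lambda_{-j}=0$, nobody shares $j$'s location, so she is isolated. Otherwise she wins when $\lambda_{-j}\xi_j<C(x_j)$. She is isolated whenever $3\lambda_{-j}\xi_j<C(x_j)$, since then, for $\xi_i<\xi_j$,
$$d(x_i,x_j)>\lambda_{-j}(3\xi_j-\xi_i)>\lambda_{-j}(\xi_i+\xi_j).$$
The exponential distribution function is concave, so $\Pr[j\text{ wins}]\le3\Pr[j\text{ is isolated}]$. Summing over $j$ gives $\mathbb E|W|\le3(m+1)$.

**Cost.** Fix $F$ with $|F|\le k$, with clusters and distances $c_j$ as in Lemma 3. If $\lambda^*>s$, some $m+1$ agents pairwise satisfy $d(x_j,x_l)>s(\xi_j+\xi_l)$. At most one of them per cluster has $c_j\le s\xi_j$. So at least $m+1-k$ agents have $\xi_j<c_j/s$.

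The number of such agents is stochastically at most $\mathrm{Poisson}(\operatorname{cost}(F)/s)$. Thus $\lambda^*$ is stochastically at most $\operatorname{cost}(F)/\Gamma$, where $\Gamma$ is a sum of $m+1-k$ independent unit exponentials. Hence
$$\mathbb E\lambda^*\le\frac{\operatorname{cost}(F)}{m-k}.$$

Finally, $\lambda^*$ is nonincreasing in each $\xi_j$, while $\min_{j\in A}\xi_j$ is nondecreasing for each cluster $A$. By Harris's inequality, such functions of independent variables are negatively correlated. So
$$\mathbb E\Big[\lambda^*\,|A|\min_{j\in A}\xi_j\Big]\le\mathbb E\lambda^* .$$
The argument of Lemma 3(a) now gives
$$\mathbb E\operatorname{cost}(W)\le k\,\mathbb E\lambda^*+2\operatorname{cost}(F)\le\Big(2+\frac k{m-k}\Big)\operatorname{cost}(F).$$
Taking the infimum over $F$ proves Theorem 3. ∎

## References

1. S. Goel and W. Hann-Caruthers. Optimality of the coordinate-wise median mechanism for strategyproof facility location in two dimensions. *Social Choice and Welfare*, 2023.
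2. N. Gravin and J. Jia. Approximation guarantees of median mechanism in $\mathbb R^d$. *STOC*, 2025.
3. J. Jia. Strategyproof aggregation in Euclidean spaces: rigidity and median optimality. arXiv:2609.19394.
4. Z. Barak. Facility location mechanism design: breaking the deterministic barrier. arXiv:2605.24750.
5. A. Procaccia and M. Tennenholtz. Approximate mechanism design without money. *ACM Transactions on Economics and Computation*, 2013.
6. P. Lu, X. Sun, Y. Wang and Z. Zhu. Asymptotically optimal strategy-proof mechanisms for two-facility games. *EC*, 2010.
7. Ma and Peng. Breaking the 4-approximation barrier in strategyproof two-facility location. arXiv:2608.09061.
8. H. Aziz, S. Mackenzie and M. Suzuki. Anchoring for truthfulness: the random-anchor volume mechanism for multi-facility location. arXiv:2608.16550.
9. J. Jia. Product gap mechanisms for multi-facility location. arXiv:2608.19633.
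10. D. Fotakis and C. Tzamos. Strategyproof facility location for concave cost functions. *Algorithmica*, 2016.
11. D. Fotakis and C. Tzamos. On the power of deterministic mechanisms for facility location games. *ACM Transactions on Economics and Computation*, 2014.
12. D. Fotakis and C. Tzamos. Winner-imposing strategyproof mechanisms for multiple facility location games. *Theoretical Computer Science*, 2013.
13. W. Johnson and R. Mehl. Reaction kinetics in processes of nucleation and growth. *Transactions of the AIME*, 1939.
14. G. Miller, R. Peng and S. Xu. Parallel graph decompositions using random shifts. *SPAA*, 2013.
15. A. Meyerson. Online facility location. *FOCS*, 2001.
16. K. Nissim, R. Smorodinsky and M. Tennenholtz. Approximately optimal mechanism design via differential privacy. *ITCS*, 2012.
17. G. Last and M. Penrose. *Lectures on the Poisson Process*. Cambridge University Press, 2017.
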